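\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{A Compact Attractor of Shock-Free Motions for Entropy Solutions of the One-Dimensional Compressible Euler Equations with Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a polytropic gas of finite mass lying on a flat ground under constant gravity, with vacuum above it. Smooth motions near the equilibrium are known to exist on long finite time intervals, but a general motion contains shocks. For adiabatic exponents $5/3\le\gamma<3$ we prove that every entropy solution, however large and whatever its vacuum regions, converges in $L^1$ to a compact set which depends only on the total mass. This set consists of classical solutions defined for all real times. Each of them has a single vacuum boundary and is given by a variational formula in terms of one function of one variable. The energy which survives is bounded in terms of the mass alone. The main step is a classification of all finite energy solutions which exist for all real times and dissipate no entropy. It is obtained by converting the kinetic formulation of the equations into an obstacle problem for a fractional Laplacian.
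\end{abstract}

\section{Introduction}

This paper describes the final behaviour of a gas lying on the ground $x=0$ under a constant gravity $g>0$. The density $\rho$ and the velocity $u$ obey
\begin{align}
\rho_t+(\rho u)_x&=0,\label{E1}\\
(\rho u)_t+(\rho u^2+P)_x&=-g\rho\label{E2}
\end{align}
for $x>0$, with $\rho u=0$ at $x=0$. The pressure is $P=\kappa\rho^\gamma$, the total mass $M$ is finite, and we assume
\[5/3\le\gamma<3.\]
This covers the monatomic gas, $\gamma=5/3$, and shallow water between a plane beach and a vertical wall, $\gamma=2$. We use the notation
\[\theta=\frac{\gamma-1}{2},\qquad \sigma=\rho^\theta,\qquad N=\frac{2\gamma}{\gamma-1},\qquad \lambda=\frac{N-3}{2}.\]
Thus $\theta(N-2)=1$, $\rho=\sigma^{N-2}$ and $0<\lambda\le1$. We choose units in which $g=M=1$ and $P=\theta\sigma^N/N$. The equilibrium is then
\[u=0,\quad \sigma^2=2(N-2)(x_+-x)_+,\qquad x_+=\frac{\sigma_0^2}{2(N-2)},\quad\sigma_0^N=N(N-2),\]
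and the energy is
\[E=\int_0^\infty\Big(\frac{u^2}{2}+\frac{\sigma^2}{2N}+x\Big)\rho\,dx .\]

For $1<\gamma\le2$ and any fixed $T$, Hsu, Lin, Makino and Yang \cite{HLMY} constructed smooth solutions on $[0,T]$ which follow a time periodic solution of the linearized problem. These solutions have a physical vacuum boundary in the sense of Liu \cite{Liu}, that is, $\sigma^2$ vanishes like the distance to the boundary. The local theory of such boundaries is developed in \cite{JM} and \cite{CS}. All these results concern finite time intervals. Entropy solutions exist for all time and for large data, and one would like to know where they go.

Let us recall what is known for related problems. Without gravity, space periodic entropy solutions decay to a constant state, by the work of Glimm and Lax \cite{GL} and of Chen and Frid \cite{CF}. With friction, a gas of finite mass approaches the Barenblatt profile \cite{HPW}. In a stratified gas without friction, decay to rest is not to be expected. The computations of Shefter and Rosales \cite{SR}, for a weakly nonlinear model with variable entropy, suggest that the shocks die out and leave a shock-free oscillation; see also Temple and Young \cite{TY} on periodic sound waves. We know of no theorem of this type for \eqref{E1}, \eqref{E2}.

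We prove that every entropy solution approaches one compact set $\mathfrak A$ of shock-free states (Theorem \ref{main}). We assume no smallness, no bound on the variation, no condition on the vacuum, and no bound which is uniform in time. The motions in $\mathfrak A$ exist for all real $t$. They occupy a single interval $0\le x<x_F(t)$ and are of class $C^1$ there. In the original units their energy is less than $8gMx_+$, and the energy of every entropy solution eventually falls below this value. They correspond one to one to the solutions of the scalar equation \eqref{B} below. For $\gamma=5/3$ they satisfy the physical vacuum condition at almost every time, although nothing of the kind is required of the data.

We explain where the difficulty lies. The total dissipation is finite, so limits of time translates dissipate nothing; this step is in the spirit of \cite{CF}. But such a limit is only known to be measurable. It could be unbounded, and it could contain vacuum anywhere. We show that it is one of the motions above (Theorem \ref{rigid}).

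The kinetic formulation of Lions, Perthame and Tadmor \cite{LPT} describes the gas by particles whose labels fill the interval between the two Riemann invariants. We follow these particles along level curves of potentials. Such curves and their crossings were used by Ancona, Marconi and Talamini \cite{AMT}, \cite{Ta} to prove Liouville and trace theorems for bounded solutions of strictly hyperbolic systems. One also needs to follow the missing labels, which we call holes, but the usual entropies for this purpose are not available in the presence of vacuum. We obtain a conserved density of holes by applying $(-\partial_\xi^2)^\lambda$ to the kinetic density. It leads to an obstacle problem, which resembles that of Lax and Levermore \cite{LL} for dispersive limits. The final formula is a global form of the hodograph transformation, which Carrier and Greenspan \cite{CG} applied to the beach problem.

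The density of holes is nonnegative only when $\lambda\le1$, and we do not settle the case $1<\gamma<5/3$. Nor do we study which nonconstant solutions \eqref{B} has, or whether an entropy solution approaches a single trajectory in $\mathfrak A$.

\section{Preparatory analysis of entropy solutions}

Let $\omega(y)=c_\lambda(1-y^2)_+^\lambda$, where $c_\lambda$ makes $\int\omega\,dy=1$. Then $\int y^2\omega\,dy=1/N$. For a state $U=(\rho,\rho u)$, with $u=0$ if $\rho=0$, put
\[\chi(\xi)=c_\lambda\big(\sigma^2-(\xi-u)^2\big)_+^\lambda,\quad
\eta^\psi=\int\psi\chi\,d\xi,\quad q^\psi=\int\big(u+\theta(\xi-u)\big)\psi\chi\,d\xi .\]
These are the weak entropy pairs \cite{LPT}. The choices $\psi=1,\ \xi,\ \xi^2/2$ give the mass, the momentum, and the sum of the kinetic and internal energy.

We express the boundary condition by reflection: $\rho$ is extended evenly and $u$ oddly to $x<0$. Put
\[\mu^\psi=-\partial_t\eta^\psi-\partial_xq^\psi-\sgn(x)\,\eta^{\psi'} .\]
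An \emph{entropy solution} is such a pair on $(0,\infty)\times\R$ with the following properties.
\begin{itemize}
\item On each bounded time interval it is bounded and has bounded support, and $\int_0^\infty\rho\,dx=1$.
\item $\mu^\psi\ge0$ in the sense of distributions for every convex $\psi\in C^1(\R)$.
\end{itemize}
For bounded data with bounded support, such solutions are produced by the fractional step method; see \cite{DCL}, and \cite{LPS} for the compactness in our range of $\gamma$. We do not use the way in which a solution is obtained, and we do not need uniqueness.

Constants $C$ may depend on the solution. We write $\mu^*=\mu^{\xi^2/2}$.

\begin{proposition}\label{est}
For an entropy solution, $E(t)$ agrees almost everywhere with a nonincreasing function. If $E_0=E(0+)$, then $\mu^*$ has total mass at most $2E_0$, and
\begin{equation}\label{dom}
|\mu^\psi|\le\|\psi''\|_{L^\infty}\,\mu^* .
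\end{equation}
Uniformly in $t$,
\begin{equation}\label{hi}
\int_t^{t+1}\!\!\int_\R\rho^{\gamma+1}\,dx\,ds\le C,\qquad
\int_t^{t+1}\!\!\int_{|x|<R}\int|\xi|^3\chi\,d\xi\,dx\,ds\le C(R).
\end{equation}
Moreover $|u|+\sigma\le C+t$, and $\rho=0$ for $|x|>C(1+t)^2$.
\end{proposition}
Proof. Since $\frac{d}{dt}\int|x|\rho=\int\sgn(x)\rho u$, the measure $-2\,dE$ is the time marginal of $\mu^*$. The convexity of $\|\psi''\|_{L^\infty}\xi^2/2\pm\psi$ gives \eqref{dom}.

Test the momentum equation with the Lipschitz function $n=\int_0^x\rho$. This gives $\frac{d}{dt}\int\rho u\,n=\int\rho P-\int\rho|n|$, and hence the first bound in \eqref{hi}. For $\psi=\xi|\xi|$ we have
\[q^\psi=\theta\int|\xi|^3\chi\,d\xi+(1-\theta)u\int\xi|\xi|\chi\,d\xi\ge\theta\int|\xi|^3\chi\,d\xi.\]
Testing the balance law of this $\psi$ with $\max(-R,\min(x,R))$ gives the second bound.

Finally, the convex function $\psi(t,\xi)=(|\xi|-C-t)_+^2$ satisfies $\psi_t+|\psi_\xi|=0$. So $\int\eta^\psi dx$ does not increase, and it vanishes for small $t$ if $C$ is large. The bound on the support follows from \eqref{E1}. $\square$

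\section{Shock-free solutions generated by a function of one variable}

For a continuous function $B$ on $\R$ and $\sigma>0$ write
\[\bar B(\tau,\sigma)=\int B(\tau+\sigma y)\,\omega(y)\,dy .\]
Let $\mathfrak B$ be the set of those $B$ for which $A(\tau)=\tau^2/2-B(\tau)$ is convex and
\begin{equation}\label{B}
\sup_{\sigma>0}\Big\{\bar B(\tau,\sigma)-\frac{\sigma^2}{2N}-\sigma^{2-N}\Big\}=0\qquad\mbox{for all }\tau\in\R .
\end{equation}
The constant $B=x_+$ belongs to $\mathfrak B$ and will give the equilibrium. The linearization of \eqref{B} at this constant is $\bar B(\cdot,\sigma_0)=0$. It is solved by $e^{i\alpha\tau}$ when $\alpha\sigma_0$ is a nonzero root of the Bessel function $J_{N/2-1}$, and these are the frequencies found in \cite{HLMY}.

\begin{proposition}\label{Bbd}
If $B\in\mathfrak B$, then $\sqrt{2B}$ is $1$-Lipschitz and
\[0\le B\le B_*:=(1+\sqrt{N-2})^2x_+<8x_+ .\]
\end{proposition}
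Proof. Convexity gives $\bar A\ge A$, that is, $\bar B-\sigma^2/2N\le B$. So $B\ge0$ by \eqref{B}. At a point of differentiability, $0\le B(\tau+y)\le B+B'y+y^2/2$ for all $y$, whence $B'^2\le2B$. Taking $\sigma=\sigma_0$ in \eqref{B} gives $\bar B(\tau,\sigma_0)\le x_+$. So $B\le x_+$ at some point within distance $\sigma_0$ of $\tau$. Therefore $\sqrt{2B}\le\sqrt{2x_+}+\sigma_0=\sqrt{2B_*}$. $\square$\medskip

For $B\in\mathfrak B$, $t\in\R$ and $0<m\le1$ define
\begin{equation}\label{hopf}
x(t,m)=\max_{\tau\in\R,\ \sigma>0}\Big\{\bar B(\tau,\sigma)-\frac{(\tau-t)^2}{2}-\frac{\sigma^2}{2N}-m\sigma^{2-N}\Big\}.
\end{equation}
The variable $m$ will be the mass above the height $x$. With $Y=\bar A(\tau,\sigma)+m\sigma^{2-N}$, the formula reads $x+t^2/2=\max\{\tau t-Y\}$.

\begin{proposition}\label{UB}
The maximum in \eqref{hopf} is attained at a unique point $(\tau,\sigma)$. Assign $u=\tau-t$ and $\rho=\sigma^{N-2}$ to the position $x(t,m)$, and put $\rho=0$ for $x\ge x_F(t):=x(t,0+)$. This defines a solution $U_B$ for all $t\in\R$, with the following properties.
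\begin{enumerate}
\item[\rm(1)] In $0\le x<x_F(t)$ it is of class $C^1$ and $\rho>0$. It satisfies \eqref{E1}, \eqref{E2} there, and $u(t,0)=0$.
\item[\rm(2)] In the same region, $u+\sigma$ is decreasing and $u-\sigma$ is increasing in $x$, and
\begin{equation}\label{univ}
x+\frac{u^2}{2}+\frac{\sigma^2}{2N}+\frac m\rho\le B_* .
\end{equation}
\item[\rm(3)] The function $x_F(t)+t^2/2$ is the convex conjugate of $A$.
\item[\rm(4)] After reflection, $\mu^\psi=0$ on $\R^2$ for every $\psi\in C^1(\R)$.
\end{enumerate}
\end{proposition}
Proof. The function $Y-\tau t$ is convex, and it has a minimum because $B$ is bounded. Since $\omega$ is continuous, $\bar A$ is of class $C^2$. Its derivatives $\bar A_{\tau\tau},\bar A_{\tau\sigma},\bar A_{\sigma\sigma}$ are
\[\frac1\sigma\int y^i\omega(y)\,dA'(\xi),\qquad y=\frac{\xi-\tau}{\sigma},\quad i=0,1,2 .\]
An integration by parts gives $\bar A_{\tau\tau}=\bar A_{\sigma\sigma}+(N-1)\bar A_\sigma/\sigma$. At a minimum point we have $\bar A_\tau=t$ and $\bar A_\sigma=(N-2)m\sigma^{1-N}>0$. Hence
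\[Y_{\sigma\sigma}=Y_{\tau\tau}>|Y_{\tau\sigma}|\]
there. So the minimum point is unique, and it is a $C^1$ function of $(t,m)$.

Put $w=\tau+\sigma$, $z=\tau-\sigma$ and $a_\pm=Y_{\tau\tau}\pm Y_{\tau\sigma}>0$. Differentiating $Y_\tau=t$ and $Y_\sigma=0$, we obtain
\begin{equation}\label{wz}
a_+w_t=a_-z_t=1,\qquad a_+w_m=-a_-z_m=(N-2)\sigma^{1-N}.
\end{equation}
These relations give $\tau_t=\theta\sigma^{N-1}\sigma_m=P_m$. Also $x_t=u$ and $x_m=-1/\rho$ by \eqref{hopf}, and $x(t,1)=0$ by \eqref{B}. We have obtained the Lagrangian form of the problem, which proves (1). Part (2) follows from \eqref{wz} and Proposition \ref{Bbd}. Part (3) follows by letting $m\to0$.

For (4), it remains to see that the entropy flux through the path $m=\mbox{const}$, which is $O(\rho)$, disappears as $m\to0$. If $\sigma$ does not tend to $0$, then $\bar A-\tau t$ has a minimum point with $\sigma>0$. Then $A$ is affine with slope $t$ on an interval. This happens for at most countably many $t$, and dominated convergence applies. $\square$

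\begin{proposition}\label{cpt}
The set $\mathfrak A=\{U_B(0,\cdot):B\in\mathfrak B\}$ is compact in $L^1(0,\infty)$. Each $U_B$ is a continuous curve in $\mathfrak A$.
\end{proposition}
Proof. By Proposition \ref{Bbd}, $\mathfrak B$ is precompact for locally uniform convergence. For fixed $t$ and $m$, the maximum points lie in a compact subset of $\R\times(0,\infty)$ which does not depend on $B$. So $\mathfrak B$ is closed, and the unique maximum point depends continuously on $(B,m)$. By \eqref{univ} and dominated convergence, $B\mapsto U_B(0,\cdot)$ is continuous. Finally $U_B(t,\cdot)=U_{B(\cdot+t)}(0,\cdot)$. $\square$

\begin{proposition}
Let $\gamma=5/3$ and $B\in\mathfrak B$. For almost every $t$, the quotient $\sigma^2/(x_F(t)-x)$ has a finite positive limit as $x\uparrow x_F(t)$.
\end{proposition}
Proof. Consider $w,z,\sigma,a_\pm$ at $m=1$ as functions of $t$. We have $w+z=2t$, so \eqref{wz} gives $1/a_++1/a_-=2$. Since $\lambda=1$,
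\[a_+=\frac{3}{4\sigma^4}\int_z^w(\xi-z)^2(w-\xi)\,dA',\qquad a_-=\frac{3}{4\sigma^4}\int_z^w(\xi-z)(w-\xi)^2\,dA'.\]
Thus $a_\pm$, $w'$ and $z'$ are locally Lipschitz. Up to locally bounded functions,
\[a_+''=3\sigma^{-2}w'\,(A'\circ w)',\qquad a_-''=3\sigma^{-2}z'\,(A'\circ z)',\]
and both right-hand sides are nonnegative measures. The relation $1/a_++1/a_-=2$ shows that $a_+''/a_+^2+a_-''/a_-^2$ is locally bounded. So both measures are locally bounded functions, and $A'$ is locally Lipschitz.

Consequently almost every $t$ has the form $A'(\tau_0)$, where $A''(\tau_0)=\alpha$ exists and is positive. As $m\to0$, the equations for the maximum point give $\tau-\tau_0=o(\sigma)$ and $m\sigma^{2-N}\sim\alpha\sigma^2/(N(N-2))$. Hence $x_F-x\sim\alpha\sigma^2/(2(N-2))$. $\square$

\section{Convergence to shock-free solutions}

We can now state the main result. Let $E_*$ be the supremum of $E$ on $\mathfrak A$. By \eqref{univ}, $E_*\le B_*<8x_+$.

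\begin{theorem}\label{main}
Let $5/3\le\gamma<3$, and let $U$ be any entropy solution.
\begin{enumerate}
\item[\rm(1)] Every sequence $t_n\to\infty$ has a subsequence such that, for some $B\in\mathfrak B$,
\[U(t_n+\cdot,\cdot)\to U_B\quad\mbox{in }L^1([-T,T]\times(0,\infty))\mbox{ for all }T.\]
Moreover $\operatorname{dist}_{L^1}(U(t,\cdot),\mathfrak A)\to0$ as $t\to\infty$ outside a set of measure zero.
\item[\rm(2)] $\lim_{t\to\infty}E(t)\le E_*$.
\end{enumerate}
\end{theorem}

In particular, a solution with $E_0>E_*$ must dissipate energy, so it cannot remain classical.

Call $(\rho,u)$ a \emph{conservative solution} if it is measurable on $\R^2$, has the same symmetry as above, and satisfies the following conditions.
\begin{itemize}
\item For some $E_0$ and almost every $t$, we have $\int_0^\infty\rho\,dx=1$ and $E(t)\le E_0$.
\item $\mu^\psi=0$ for every smooth $\psi$ such that $\psi'$ and $\psi''$ are bounded.
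\end{itemize}
No pointwise bound is included in this definition.

\begin{theorem}\label{rigid}
Let $5/3\le\gamma<3$. The conservative solutions are exactly the solutions $U_B$ with $B\in\mathfrak B$.
\end{theorem}

Theorem \ref{rigid} is proved in Section 5. To deduce Theorem \ref{main} we need the following known result; see also \cite{LW} for $\gamma\le5/3$.\medskip

\noindent\textbf{Compensated Compactness Theorem} (Chen and Perepelitsa \cite{CP}, Sections 5--7). \textit{Let $U_n$ be a sequence of measurable functions of $(t,x)$ for which $\rho_n^{\gamma+1}+\rho_n^{\gamma+\theta}+\rho_n|u_n|^3$ is bounded in $L^1_{\rm loc}$. Suppose that $\partial_t\eta^\psi(U_n)+\partial_xq^\psi(U_n)$ is precompact in $H^{-1}_{\rm loc}$ for every $\psi\in C_c^2(\R)$. Then a subsequence of $U_n$ converges almost everywhere.}\medskip

We also need an estimate of the high speeds, whose proof is in Appendix A.

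\begin{lemma}\label{tail}
For an entropy solution there are $C$ and $V_0$ such that
\[\int_J\int_0^\infty\!\!\int(|\xi|-V)_+\,\chi\,d\xi\,dx\,dt\le C+C|J|V^{-2}\]
for all $V\ge V_0$ and all intervals $J\subset(0,\infty)$ with $|J|\ge1$.
\end{lemma}

\noindent\textbf{Proof of Theorem \ref{main}.} (1) Put $U_n=U(t_n+\cdot,\cdot)$. For $\psi\in C_c^2$ we have $|\eta^\psi|+|q^\psi|+|\eta^{\psi'}|\le C\rho$. By Proposition \ref{est}, the sequence $\partial_t\eta^\psi(U_n)+\partial_xq^\psi(U_n)$ is locally bounded both in the space of measures and in $W^{-1,\gamma+1}$. Since $\gamma+1>2$, it is precompact in $H^{-1}_{\rm loc}$ by Murat's lemma. So a subsequence of $U_n$ converges almost everywhere.

The energy bound makes the sequence tight and equi-integrable, so it converges in $L^1$ on strips. By \eqref{hi}, the entropies and fluxes converge in $L^1_{\rm loc}$ whenever $\psi'$ is bounded. The translates of the finite measure $\mu^*$ tend to zero on compact sets. By \eqref{dom} and Fatou's lemma the limit is a conservative solution, and hence it is some $U_B$.

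Suppose now that the $t_n$ are Lebesgue points of $t\mapsto U(t)\in L^1$. For $\psi,\varphi\in C_c^\infty$ and almost every $s\in(0,1)$, the balance law gives
\[\Big|\int\big(\eta^\psi(U(t_n+s))-\eta^\psi(U(t_n))\big)\varphi\,dx\Big|\le Cs+o(1).\]
Therefore $\eta^\psi(U(t_n))$ converges weakly to $\eta^\psi(U_B(0))$.

Let $\nu_x$ be a Young measure of $U(t_n,x)$. The $\nu_x$-mean of the kernel $\chi$ is the kernel of $U_B(0,x)$. So the kernel of $\nu_x$-almost every state is supported in the support of the latter. Such a state has smaller density than $U_B(0,x)$ unless it is equal to it. But the mean density equals the density of $U_B(0,x)$. Thus $\nu_x$ is a Dirac mass, and $U(t_n)\to U_B(0)$ in $L^1$.\medskip

(2) Let $\langle\cdot\rangle_n$ denote the mean over $[2^n,4^n]$ with respect to $dt/t$. Put
\[e_V(t)=\int_0^\infty\!\!\int(|\xi|-V)_+^2\,\chi\,d\xi\,dx .\]
On the support of $\chi$ we have $|\xi|\le C+t$. So for $t\ge1$ and $2^n\ge V$,
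\[(|\xi|-V)_+^2\le2\int_V^{2^n}(|\xi|-V')_+\,dV'+Ct\,(|\xi|-2^n)_+ .\]
Apply Lemma \ref{tail} to the first term on each interval $[2^i,2^{i+1}]$, $n\le i<2n$, and to the second term on $[2^n,4^n]$. For $V\ge V_0$ we get
\begin{equation}\label{eV}
\langle e_V\rangle_n\le C/V+C/n .
\end{equation}

Let $S=\int_0^\infty x\rho u\,dx$. The momentum equation gives the virial identity
\begin{equation}\label{vir}
E=\mathcal K-S',\qquad\mathcal K=\int_0^\infty\Big(\frac32\rho u^2+\frac{\gamma}{\gamma-1}P\Big)dx .
\end{equation}
Since $\int x^2\rho\,dx\le Ct^2$, we have $|S|\le VE_0+Ct\sqrt{e_V}$. Integration by parts and \eqref{eV} give $\limsup|\langle S'\rangle_n|\le CV^{-1/2}$ for every large $V$. Hence $\langle S'\rangle_n\to0$.

Let $\mathcal K_V$ be the part of $\mathcal K$ coming from the states with $|u|+\sigma\le2V$. Then $\mathcal K-\mathcal K_V\le Ce_V$. On these states the integrand of $\mathcal K$ is a Lipschitz function of $U$, and for large $V$ they include all values of every $U_B$. For $U_B$, the identity \eqref{vir} holds with $E\le E_*$ and with $S$ uniformly bounded. Part (1) therefore gives
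\[\limsup_{t\to\infty}\frac1T\int_t^{t+T}\mathcal K_V\,ds\le E_*+\frac CT\qquad\mbox{for every }T .\]
So $\limsup\langle\mathcal K_V\rangle_n\le E_*$. We conclude that $\lim E(t)=\lim\langle E\rangle_n\le E_*+C/V$, and we let $V\to\infty$. $\square$

\section{Rigidity of conservative solutions}

By Proposition \ref{UB}, every $U_B$ is conservative. We fix a conservative solution and prove the converse. From now on $x\ge0$.

\subsection{Particles and boundedness}

Put $\tau=u+t$, $z=\tau-\sigma$ and $w=\tau+\sigma$. We call $(z,w)$ the \emph{band}. For a \emph{label} $\xi\in\R$ put
\[f_\xi=\chi(\xi-t)=c_\lambda(w-\xi)_+^\lambda(\xi-z)_+^\lambda,\qquad v_\xi=u+\theta(\xi-\tau).\]
The shift by $t$ cancels the gravity, and
\[\partial_tf_\xi+\partial_x(v_\xi f_\xi)=0\qquad\mbox{in }x>0 .\]
This holds first as a distribution in $(t,x,\xi)$, and then for each $\xi$ by continuity. The class of conservative solutions is invariant under the time reversal $(t,u,\xi)\mapsto(-t,-u,-\xi)$.

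Locally in $(t,\xi)$ we have $f_\xi\le C\sigma^{2\lambda}$ and $|v_\xi f_\xi|\le C(\sigma^{2\lambda}+\sigma^{2\lambda+1})$. Both are at most $C(1+\rho)$. The energy bounds $\rho$ in $L^\infty_tL^\gamma_x$. The momentum equation, integrated over $(x,\infty)$, bounds $\rho$ in $L^\infty_xL^\gamma_t$, locally in $t$.

For almost every $\xi$, the functions $f_\xi$ and $v_\xi f_\xi$ are integrable on every strip of bounded duration. For such labels let
\[\Psi_\xi(t,x)=\int_x^\infty f_\xi\,dx',\qquad W_\xi(t)=\Psi_\xi(t,0).\]
Then $\partial_x\Psi_\xi=-f_\xi$ and $\partial_t\Psi_\xi=v_\xi f_\xi$. By the bounds above, $\Psi_\xi$ has a version which is continuous on $x\ge0$, and it tends to $0$ as $x\to\infty$, locally uniformly in $t$. Moreover $W_\xi$ is locally absolutely continuous. Its derivative $a(t,\xi)$ is the weak limit in $L^\gamma_{\rm loc}$ of $\epsilon^{-1}\int_0^\epsilon v_\xi f_\xi\,dx$.

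For even $\psi$ the flux $q^\psi$ is odd in $x$. Testing $\mu^\psi=0$ with $\varphi(t)(1-|x|/\epsilon)_+$, we find
\begin{equation}\label{odd}
a(t,t+y)=-a(t,t-y).
\end{equation}
The mass and the energy give, for almost every $t$ and then by continuity for all $t$,
\begin{equation}\label{mom}
\int W_\xi(t)\,d\xi=1,\qquad\int(\xi-t)^2W_\xi(t)\,d\xi\le2E_0 .
\end{equation}

Call $H$ a \emph{potential} if it is continuous on $x\ge0$ and its weak derivatives locally satisfy $|H_x|\le C(1+\sigma^{2\lambda})$ and $|H_t|\le C(1+\sigma^{2\lambda+1})$. Each $\Psi_\xi$ is a potential. The next lemma is proved in Appendix B.

\begin{lemma}\label{curve}
Fix a label $b$ as above and a potential $H$. For almost every $p>0$, each component of $\{t:W_b(t)>p\}$ carries a continuous curve $x=\Gamma(t)$ on which $\Psi_b=p$. The curve vanishes at the finite endpoints of the component. Almost everywhere on it, $f_b>0$ and $\Gamma'=v_b$. The function $H(t,\Gamma(t))$ is absolutely continuous on bounded intervals, with derivative $H_t+v_bH_x$.
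\end{lemma}

We call $\Gamma$ the \emph{$b$-curve of level $p$}. Along it,
\begin{equation}\label{cross}
\frac{d}{dt}\Psi_\xi(t,\Gamma(t))=\theta(\xi-b)f_\xi .
\end{equation}

\begin{proposition}\label{wall}
Let $H$ be a potential such that $H(\cdot,0)$ is locally absolutely continuous. Suppose that $H_x\le0$, and that $H_t+v_bH_x\ge0$ where $f_b>0$. Then $\frac{d}{dt}H(t,0)\ge0$ for almost every $t$ with $a(t,b)>0$.

Furthermore $a(t,\xi)\ge0$ for $t<\xi$, and $a(t,\xi)\le0$ for $t>\xi$.
\end{proposition}
Proof. For almost every $t$ with $W_b'(t)>0$, Lemma \ref{curve} applies to the level $W_b(t)$. Its curve starts at $(t,0)$. For $t'$ slightly larger than $t$ we have $H(t',0)\ge H(t',\Gamma(t'))\ge H(t,0)$. This proves the first assertion.

Take $H=\Psi_\xi$ with $\xi>b$. For almost every $(t,b,\xi)$ we see that $a(t,b)>0$ implies $a(t,\xi)\ge0$. If $a(t,\cdot)$ were positive on a subset of $(-\infty,t)$ of positive measure, it would be nonnegative on $(t,\infty)$. This contradicts \eqref{odd}. So $a(t,\cdot)\le0$ on $(-\infty,t)$, and \eqref{odd} gives the rest. $\square$\medskip

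Thus $W_\xi$ is nondecreasing up to the time $\xi$ and nonincreasing afterwards. By \eqref{mom} it tends to $0$ as $t\to\pm\infty$, for almost every $\xi$. So the $b$-curve of a level $0<p<W_b(b)$ is a single arch, over a bounded interval $(s_-,s_+)$ which contains $b$.

\begin{proposition}\label{bdd}
Let $K=18\sqrt{E_0}$. Then $|u|+\sigma\le K$, and $\rho=0$ for $x>K^2$.
\end{proposition}
Proof. Take an arch, for almost any $(b,p)$, and put $V=b-s_-$. By \eqref{cross} and Fubini's theorem, for almost every $\xi$,
\[d(\xi):=W_\xi(s_-)-W_\xi(s_+)=\theta(b-\xi)\int_{s_-}^{s_+}f_\xi(t,\Gamma(t))\,dt .\]
On the arch $w>b$, so $f_\xi/(b-\xi)^\lambda$ is nondecreasing in $\xi<b$. Hence so is $d(\xi)/(b-\xi)^{\lambda+1}$. On $J=[s_--V/4,\,s_-+V/4]$ it follows that $d(\xi+V/2)\ge d(\xi)/9$. On the other hand, \eqref{mom} and $s_+\ge b$ give
\[\int_Jd\,d\xi\ge1-\frac{36E_0}{V^2},\qquad\int_{J+V/2}d\,d\xi\le\frac{32E_0}{V^2}.\]
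Therefore $V\le K$. By time reversal, $s_+-b\le K$.

So $W_b(t)=0$ when $|b-t|\ge K$, which means that $|u|+\sigma\le K$. Then $|v_b|\le K$ on the arches, and their height is at most $K^2$. $\square$\medskip

Now $\Psi_\xi$ is defined for every $\xi$. It is Lipschitz in $(t,x)$ and H\"older continuous of order $\lambda$ in $\xi$, and
\begin{equation}\label{cone}
|\partial_t\Psi_\xi|\le K|\partial_x\Psi_\xi| .
\end{equation}
The function $a(t,\cdot)$ has the same H\"older continuity. The monotonicity of $W_\xi$ and Lemma \ref{curve} hold for every label. By a density argument, for almost every level the formula \eqref{cross} holds for all $\xi$ at once. The same is true of the corresponding formula for the potentials $\langle\Xi,\phi\rangle$, $\phi\in C_c^\infty$, which we now introduce.

\subsection{Holes}

By a formula of Getoor \cite{Ge}, which is elementary for $\lambda=1$, the function $(-\partial_y^2)^\lambda(\sigma^2-y^2)_+^\lambda$ equals a positive constant on $|y|<\sigma$, and this constant does not depend on $\sigma$. Let $L$ be the multiple of $(-\partial_\xi^2)^\lambda$ for which $Lf=1$ on the band. Define distributions in $\xi$ by
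\[h=1-Lf,\qquad j=\xi-t-L(vf),\qquad\Xi=x+\frac{t^2}{2}-\xi t+L\Psi .\]
Then $\partial_x\Xi=h$ and $\partial_t\Xi=-j$. We regard $h$ as the density of holes and $j$ as its flux. In vacuum, $h=1$ and $j=\xi-t$.

\begin{lemma}\label{hole}
The distribution $h$ is a nonnegative measure. It vanishes on the band and satisfies $h\ge d\xi$ outside the band. For every interval $I$ we have $h(I)\le|I|+2\sigma$. For every $b$,
\begin{equation}\label{flux}
j-v_bh=\theta(\xi-b)h+(1-\theta)k,\qquad k(\xi)=\int_\tau^\xi h .
\end{equation}
\end{lemma}
Proof. If $\lambda=1$, then $h=1_{\R\setminus(z,w)}+\sigma(\delta_z+\delta_w)$.

Let $\lambda<1$. Outside $[z,w]$ we have $-Lf(\xi)=c\int f_\zeta|\xi-\zeta|^{-1-2\lambda}d\zeta$ with $c>0$, and this function is integrable. For any compactly supported $\varphi\in C^\lambda$ and any test function $\phi$,
\begin{equation}\label{atom}
\big\langle L\varphi,\phi\big((\cdot-\xi_0)/\epsilon\big)\big\rangle=O(\epsilon^{1-\lambda}).
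\end{equation}
So $Lf$ has no singular part at $z$ or $w$. Since $\int Lf=0$, the measure $-Lf$ has mass $2\sigma$ outside the band. This proves the assertions on $h$.

Put $y=\xi-\tau$. The Fourier transform gives $\partial_y\big(L(yf)-yLf\big)=2\lambda Lf$. By parity,
\[L(yf)=yLf+2\lambda\int_0^yLf .\]
Insert this in $j=u+y-uLf-\theta L(yf)$ and use $2\lambda\theta=1-\theta$. The result is $j=v_\xi h+(1-\theta)k$, which is \eqref{flux}. $\square$\medskip

In particular $j=0$ on the band. If $b$ lies in the band, then the restriction of $j-v_bh$ to $\xi>b$ is a nonnegative measure carried by $[w,\infty)$.

The flux of holes at the ground is $\beta=-\partial_t\Xi(t,0)=\xi-t-La$. For almost every $t$ it is a measure in $\xi$, with locally uniformly bounded mass, because it is a weak limit of averages of $j$.

\begin{proposition}\label{beta}
For almost every $t$, we have $\beta\ge0$ on $\xi>t$ and $\beta\le0$ on $\xi<t$.
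\end{proposition}
Proof. Let $b_0=\inf\{b>t:a(t,b)>0\}$, with $b_0=\infty$ if this set is empty. Apply Proposition \ref{wall} to $H=-\langle\Xi,\phi\rangle$, where $b$ is rational and $\phi\ge0$ runs through a countable dense set of test functions supported in $(b,\infty)$. This gives $\beta\ge0$ on $(b_0,\infty)$.

On $(t,b_0)$ the function $a$ vanishes. There $La=0$ if $\lambda=1$. If $\lambda<1$, then by \eqref{odd}
\[-La(\xi)=c\int_{b_0}^\infty a(t,\zeta)\big(|\xi-\zeta|^{-1-2\lambda}-|\xi+\zeta-2t|^{-1-2\lambda}\big)d\zeta\ge0 .\]
Finally suppose $t<b_0<\infty$. If $\lambda<1$, there is no atom at $b_0$, by \eqref{atom}. If $\lambda=1$, the atom is a positive multiple of $\partial_\xi a(t,b_0+)$, which is nonnegative. The assertion for $\xi<t$ follows from \eqref{odd}. $\square$

\subsection{Absence of holes below the particles}

The next proposition is the core of the proof. It says that a label which occurs somewhere above a point also occurs at that point.

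\begin{proposition}\label{nohole}
For almost every $Q=(t,x)$, the set $I(Q)=\{\xi:\Psi_\xi(Q)>0\}$ is equal to the band at $Q$.
\end{proposition}
Proof. At Lebesgue points in $x$, the band is contained in $I(Q)$.

For the converse, fix $b$ and a $b$-curve $\Gamma$ of a level $p>0$, over $(s_-,s_+)$. We show that for almost every $Q=(t_0,x_0)$ it is impossible to have
\begin{equation}\label{bad}
\Psi_b(Q)>p\qquad\mbox{and}\qquad f_\xi(Q)=0\mbox{ for all }\xi\ge b .
\end{equation}
Taking rational $b$ and a sequence of levels tending to $0$, we then get $I(Q)\subset(-\infty,w)$, and $I(Q)=\emptyset$ in vacuum. Time reversal gives $I(Q)\subset(z,\infty)$.

The first condition in \eqref{bad} implies $s_-<t_0<s_+$ and $x_0<\Gamma(t_0)$. Put
\[G(t,\xi)=\Psi_\xi(t,\Gamma(t)),\qquad\Omega=\{(\xi,r):\xi>b,\ r<W_\xi(s_+)\}.\]
By \eqref{cross}, $G$ is nondecreasing in $t$ for $\xi>b$, and nonincreasing in $t$ for $\xi<b$.\medskip

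\emph{Step 1. The holes below $\Gamma$ must cross $\Gamma$.} We claim that for almost every $t_0$ and all nonnegative $F\in C_c^1(\Omega)$,
\begin{equation}\label{transport}
\int_0^{\Gamma(t_0)}\!\big\langle h,F(\xi,\Psi_\xi)\big\rangle(t_0,x)\,dx
\le\int_{t_0}^{s_+}\!\big\langle j-v_bh,F(\xi,\Psi_\xi)\big\rangle(t,\Gamma(t))\,dt .
\end{equation}
Let a superscript $\epsilon$ denote mollification in $\xi$ at the scale $\epsilon$. Fix $\xi$. Apply Green's formula to the Lipschitz functions $F=F(\xi,\Psi_\xi)$ and $\Xi^\epsilon(\xi)$ on the region $\mathcal R=\{t_0<t<s_+,\ 0<x<\Gamma(t)\}$. We obtain
\[\int_{t=t_0}\!Fh^\epsilon dx+\int_{x=0}\!F\beta^\epsilon dt-\int_\Gamma F(j^\epsilon-v_bh^\epsilon)\,dt
=\iint_{\mathcal R}F_rf_\xi\,(j^\epsilon-v_\xi h^\epsilon)\,dx\,dt .\]
Where $f_\xi>0$, the label $\xi$ lies in the band and $k(\xi)=0$. So \eqref{flux} gives
\[|j^\epsilon-v_\xi h^\epsilon|(\xi)\le C\,h([\xi-\epsilon,\xi+\epsilon]).\]
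This quantity is uniformly bounded, and it vanishes for small $\epsilon$. Integrate in $\xi$ and let $\epsilon\to0$. The right-hand side disappears by dominated convergence.

At $x=0$, the function $F$ is supported where $W_\xi(t)<W_\xi(s_+)$. Since $t\le s_+$, this forces $t<\xi$. So the term at the ground is nonnegative by Proposition \ref{beta}, and \eqref{transport} follows. Both sides of \eqref{transport} define nonnegative Radon measures on $\Omega$. Hence the inequality extends to indicator functions of Borel sets.\medskip

\emph{Step 2. A set which carries no holes.} Let $\mathcal T\subset(t_0,s_+)$ be a Borel set of full measure consisting of Lebesgue points of $(z,w)(t,\Gamma(t))$ at which $z<b<w$. Write $w(t)$ for the value on $\Gamma$, and put
\[O=\{(\xi,G(t,\xi)):t\in\mathcal T,\ b<\xi<w(t)\}.\]
For such $t$ and $\xi$ we have $\partial_tG(t,\xi)>0$. So $G(\cdot,\xi)$ takes the value $G(t,\xi)$ only at the time $t$. It follows that $O\subset\Omega$, and that $O$ is a Borel set, being an injective continuous image of one.

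It also follows that $(\xi,G(t,\xi))\in O$ implies $b<\xi<w(t)$. The measure $j-v_bh$ vanishes on this interval. Therefore the right-hand side of \eqref{transport} vanishes for $F=1_O$.

If \eqref{bad} holds, then $h\ge d\xi$ on $(b,\infty)$ at $Q$. Hence, for almost every $Q$ satisfying \eqref{bad}, the set
\[Z=\{\xi:(\xi,\Psi_\xi(Q))\in O\}\]
has Lebesgue measure zero.\medskip

\emph{Step 3. The set $Z$ has positive measure.} Put $D(t,\xi)=G(t,\xi)-\Psi_\xi(Q)$. Since $x_0<\Gamma(t_0)$, we have $D(t_0,\cdot)\le0$. Hence $D(s_+,\xi)\le0$ for $\xi\le b$. Also $D(t,b)=p-\Psi_b(Q)$ is a negative constant. But
\[\int D(s_+,\xi)\,d\xi=1-\int_{x_0}^\infty\rho(t_0,x)\,dx\ge0 .\]
So $D(s_+,b')>0$ for some $b'>b$.

The function $D(\cdot,b')$ is absolutely continuous and rises from a nonpositive to a positive value. By \eqref{cross}, there are $\delta>0$ and a set $\mathcal T'\subset\mathcal T$ of positive measure on which
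\[D(t,b')>0,\qquad w(t)>b'+\delta .\]
We take $\delta$ so small that $D<0$ for $b\le\xi\le b+\delta$. For each $t\in\mathcal T'$ choose a zero $\xi(t)\in(b+\delta,b')$ of $D(t,\cdot)$. Then $\xi(t)\in Z$. We claim that
\begin{equation}\label{lip}
D(t,\zeta)\le C\,(\zeta-\xi(t))_+\qquad\mbox{for all }\zeta\mbox{ and all }t\in\mathcal T' .
\end{equation}

Write $\xi=\xi(t)$, and let $t_0<t'<t$. Then $G(t',\xi)<G(t,\xi)=\Psi_\xi(Q)$. Take a $\xi$-curve $\Gamma_1$ whose level lies strictly between these two numbers. The function $W_\xi$ exceeds this level at $t_0$ and at $t$, so $\Gamma_1$ exists on $[t_0,t]$. Moreover $\Gamma_1(t_0)>x_0$ and $\Gamma_1(t')<\Gamma(t')$. By \eqref{cross},
\begin{align*}
G(t',\zeta)\le\Psi_\zeta(t',\Gamma_1(t'))&\le\Psi_\zeta(t_0,\Gamma_1(t_0))+C(\zeta-\xi)_+\\
&\le\Psi_\zeta(Q)+C(\zeta-\xi)_+ .
\end{align*}
Letting $t'\uparrow t$ proves \eqref{lip}.

At times in $\mathcal T'$ we have $f_\xi\ge c_\lambda\delta^{2\lambda}$ on $\Gamma$ for all $\xi\in(b+\delta,b')$. So for $t_1<t_2$ in $\mathcal T'$, \eqref{cross} and \eqref{lip} give
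\[\theta c_\lambda\delta^{2\lambda+1}\,|\mathcal T'\cap(t_1,t_2)|\le D(t_2,\xi(t_1))\le C\,|\xi(t_1)-\xi(t_2)| .\]
Thus $|\mathcal T'\cap(t_0,t)|$, for $t\in\mathcal T'$, is a Lipschitz function of $\xi(t)$. Its values fill a set of measure $|\mathcal T'|>0$. Hence $Z$ is not a null set, which contradicts Step 2. $\square$

\subsection{The obstacle problem}

We now complete the proof of Theorem \ref{rigid}. By \eqref{cone}, $\Psi$ does not increase when $Q$ moves into the cone $\{x'-x>K|t'-t|\}$. So every $I(Q)$ is an increasing union of bands, and hence is an open interval, possibly empty.

Put $m(Q)=\int\Psi_\xi(Q)\,d\xi$, the mass above $Q$. By \eqref{cone} and Proposition \ref{bdd}, the set $\{m>0\}$ has the form $\{x<x_F(t)\}$. The function $x_F$ is Lipschitz, bounded, and bounded away from $0$.

For small $\epsilon>0$ let $I_\epsilon(t)=I(t,x_F(t)-\epsilon)$. These intervals cover $\R$. Indeed, fix $\xi$. The times at which $I_\epsilon(t)$ lies to the left of $\xi$, and those at which it lies to the right, form two disjoint nonempty closed sets, and these cannot cover $\R$. In particular $W_\xi(\xi)>0$ for every $\xi$.\medskip

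\emph{The obstacle.} By Proposition \ref{nohole} and Lemma \ref{hole}, $h=j=0$ on $I(Q)$ for almost every $Q$. So $\Xi$ is locally independent of $Q$ on the open set where $\Psi_\xi(Q)>0$. For each $\xi$, the set of such $Q$ is nonempty and connected, by the monotonicity of $\Psi_\xi$ in $x$ and that of $W_\xi$. Hence there is a distribution $A$ on $\R$ such that $\Xi(Q)=-A$ on $I(Q)$ for every $Q$.

Fix $\xi_0$ and $Q=(t,x)$. If $t\ne\xi_0$, choose $s$ strictly between $t$ and $\xi_0$ with $W_{\xi_0}(s)>0$; otherwise take $s=t$. By $h\ge0$ and Proposition \ref{beta}, we have $\Xi(t,x)\ge\Xi(t,0)\ge\Xi(s,0)=-A$ near $\xi_0$. Therefore
\begin{equation}\label{obst}
R(Q):=L\Psi(Q)+x+\frac{t^2}{2}-\xi t+A\ge0,\qquad R(Q)=0\ \mbox{ on }\{\Psi(Q)>0\}.
\end{equation}

\emph{Convexity of $A$.} At $x=x_F(t)$ we have $\Psi=0$. So \eqref{obst} shows that $A$ is a measure and that
\[A\ge A_0(\xi):=\sup_t\big\{\xi t-t^2/2-x_F(t)\big\}.\]
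The function $A_0$ is finite and convex. For almost every $t$, the bands above the height $x_F(t)-\epsilon$ are contained in $I=I_\epsilon(t)$. Hence, by Lemma \ref{hole},
\[(A-A_0)(I)\le R(t,x_F(t))(I)=\int_{x_F-\epsilon}^{x_F}h(I)\,dx\le2\epsilon|I| .\]
The intervals belonging to these times still cover $\R$, since the condition $\xi\in I_\epsilon(t)$ is open in $t$. Their lengths are at most $2K$. Cover a compact interval by finitely many of them, with overlap at most two, and let $\epsilon\to0$. We get $A=A_0$.\medskip

\emph{The variational formula.} Let $m(Q)>0$. For any $\tau'$ and $\sigma'>0$ put
\[f'(\xi)=c_\lambda\big(\sigma'^2-(\xi-\tau')^2\big)_+^\lambda,\qquad h'=1-Lf' .\]
Then $f'$ has mass $\sigma'^{\,N-2}$. Both $L\Psi(Q)$ and $Lf'$ are finite measures, and mollification shows that $\langle L\Psi,f'\rangle=\langle Lf',\Psi\rangle$. By \eqref{obst} this means
\[m-\sigma'^{\,N-2}\Big(\tau't-x-\frac{t^2}{2}-\bar A(\tau',\sigma')\Big)=\langle R,f'\rangle+\langle h',\Psi\rangle\ge0 .\]
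Both terms on the right vanish when $(\tau'-\sigma',\tau'+\sigma')=I(Q)$. Therefore
\[x+\frac{t^2}{2}=\max_{\tau',\sigma'}\big\{\tau't-\bar A(\tau',\sigma')-m\sigma'^{\,2-N}\big\},\]
and for almost every $Q$ the maximum is attained at the actual state $(\tau,\sigma)$.

At $x=0$ we have $m=1$. So the finite convex function $\inf_\sigma\{\bar A(\tau,\sigma)+\sigma^{2-N}\}$ has the conjugate $t^2/2$, and it equals $\tau^2/2$. This is \eqref{B} for $B=\tau^2/2-A$. Thus $B\in\mathfrak B$, and the formula above is \eqref{hopf}. Since the maximum point is unique, the solution is $U_B$. $\square$\bigskip

\noindent{\bf\Large Appendix}\medskip

\noindent{\bf A. Estimate of the high speeds}\medskip

We prove Lemma \ref{tail}, with $2V$ in place of $V$. For two functions $\psi$ and $\phi$ put
\[\mathcal C(\psi,\phi)=q^\psi\eta^\phi-\eta^\psi q^\phi=\theta\iint(\xi-\xi')\psi(\xi)\phi(\xi')\chi(\xi)\chi(\xi')\,d\xi\,d\xi' .\]
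Let $\psi=\frac12(\xi-2V)_+^2$ and $\phi_V=\phi_1(\xi/V)$. Here $\phi_1$ is smooth and even, $0\le\phi_1\le1$, and it equals $0$ on $[-\frac12,\frac12]$ and $1$ outside $[-1,1]$. We claim that
\begin{equation}\label{CC}
\mathcal C(\psi,1-\phi_V)\le144\,\mathcal C(\psi,\phi_V).
\end{equation}

We may assume $u+\sigma>2V$, since otherwise both sides vanish. In $\mathcal C(\psi,\phi_V)$, the part with $\xi'>2V$ is nonnegative by symmetrization, and the remaining part has a nonnegative integrand. We keep only the part with $V\le\xi'\le3V/2$. Let $|\xi''|\le V\le\xi'\le3V/2$ and $\xi\ge2V$. Then $\xi-\xi''\le6(\xi-\xi')$. Also $\chi(\xi'')\le6\chi(\xi')$, because $\chi(\zeta)/(2V-\zeta)^\lambda$ is nondecreasing for $\zeta<2V$. The two intervals have lengths in the ratio $4$, and \eqref{CC} follows.

Put $\phi=1-145\phi_V$, so that $\mathcal C(\psi,\phi)\le0$. Since $\eta^\phi$ is even in $x$,
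\[n(t,x):=\int_0^x\eta^\phi\,dx'=\frac12\int\sgn(x-x')\,\eta^\phi\,dx' .\]
Thus $n$ is bounded, $n_x=\eta^\phi$, and $n_t=-q^\phi+r$, where
\[r=-\frac12\int\sgn(x-x')\big(\sgn(x')\eta^{\phi'}+\mu^\phi\big)\,dx' .\]
The energy bound gives $\int|\eta^{\phi'}|\,dx\le CV^{-3}$. With \eqref{dom}, this bounds $\int_J\sup_x|r|\,dt$ by $C+C|J|V^{-3}$. Now
\[\frac{d}{dt}\int\eta^\psi n\,dx=\int\Big(\mathcal C(\psi,\phi)+\eta^\psi r-\sgn(x)\,n\,\eta^{\psi'}-n\mu^\psi\Big)dx .\]
To justify this, we mollify both balance laws in $(t,x)$ and estimate the terms containing $r$ and $\mu^\psi$ before passing to the limit. Since $\int\eta^\psi dx\le C$, we obtain
\[\int_J\int\sgn(x)\,n\,\eta^{\psi'}\,dx\,dt\le C+C|J|V^{-3}.\]

For $|x|\ge4E_0$ and large $V$ we have $\sgn(x)\,n\ge\frac34-CV^{-2}\ge\frac12$. By \eqref{hi}, the integral of $\eta^{\psi'}$ over $J\times\{|x|<4E_0\}$ is at most $C|J|V^{-2}$. Hence $\int_J\int_\R\eta^{\psi'}dx\,dt\le C+C|J|V^{-2}$. By the reflection symmetry, this is the required estimate. $\square$\bigskip

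\noindent{\bf B. Level curves of the potentials}\medskip

We prove Lemma \ref{curve}. We drop the index $b$ and put $\Gamma_p(t)=|\{x>0:\Psi(t,x)>p\}|$. For almost every $t$ and every Borel function $\varphi\ge0$,
\begin{equation}\label{coarea}
\int_0^{W(t)}\varphi(p,\Gamma_p(t))\,dp=\int_0^\infty\varphi(\Psi(t,x),x)\,f(t,x)\,dx .
\end{equation}
In particular, for almost every $(t,p)$ with $0<p<W(t)$, the point $(t,\Gamma_p(t))$ avoids the set $\{f=0\}$ and any prescribed null set.

Let $F$ be smooth, with $F(0)=0$ and $F'\in C_c^\infty(0,\infty)$. Then $\int F'(p)\Gamma_p\,dp=\int F(\Psi)\,dx$. Differentiating in $t$ and using \eqref{coarea}, we find
\[\partial_t\Gamma_p=v(t,\Gamma_p)\,1_{\{W>p\}}\]
in the sense of distributions in $(t,p)$. The right-hand side is locally integrable. So for almost every $p$ the function $\Gamma_p$ has a locally absolutely continuous version $\Gamma$. By continuity, $\Psi(t,\Gamma(t))=p$ where $W>p$, and $\Gamma=0$ where $W<p$.

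Since $W$ is locally absolutely continuous, for almost every $p$ the derivative $W'$ exists and is nonzero at every point where $W=p$. Hence $\Gamma$ vanishes at the endpoints of the components of $\{W>p\}$.

Finally let $H$ be a potential. We have
\[\partial_t\big(HF'(\Psi)f\big)+\partial_x\big(HF'(\Psi)vf\big)=F'(\Psi)f\,(H_t+vH_x).\]
This follows by mollifying $H$. All the products converge, because $\sigma\in L^N_{\rm loc}$ and $4\lambda+1\le N$. Integrate in $x$, on a time interval where $W$ lies above the support of $F'$, and use \eqref{coarea}. We obtain
\[\partial_t\big[H(t,\Gamma_p(t))\big]=(H_t+vH_x)(t,\Gamma_p(t))\]
in the sense of distributions on $\{0<p<W(t)\}$. By \eqref{coarea}, for almost every $p$ the right-hand side is integrable over the bounded parts of $\{W>p\}$. This proves the lemma. $\square$

\end{document}
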